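\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\smallskip\noindent\underline{Step #1.} \emph{#2}}

\begin{document}

\title{The optimal regularity threshold for transport with measure vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study transport by incompressible velocity fields whose vorticity is a measure. The equation is well posed and propagates regularity if the vorticity has full dimension, or if the velocity is H\"older continuous with every exponent below one. For each $\alpha<1$, on the other hand, we construct a planar $C^\alpha$ field with vorticity bounded from below for which uniqueness fails, and we show that no regularity is propagated in this class. This yields a necessary and sufficient condition on the modulus of continuity.
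\end{abstract}

\maketitle

\section{Introduction and main results}

The question behind this paper is how much regularity a scalar retains when it is advected by an incompressible flow of which only the vorticity is controlled. We consider
\begin{equation}\label{eq:T}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0,& t\in(0,1),\ x\in\R^d,\\
\theta(0,x)=\theta_0(x),& x\in\R^d,
\end{cases}
\end{equation}
for an integrable velocity field such that
\begin{equation}\label{eq:A}
\operatorname{div}u=0,\qquad \operatorname{supp}u(t,\cdot)\subset B,\qquad \omega:=\curl u\in L^\infty((0,1);\mathcal M(\R^d)).
\end{equation}
Here $B$ is a fixed ball\footnote{Compact support avoids a discussion of infinity. It also allows one to place the counterexample on the torus.} and $\mathcal M$ is the space of finite measures. In the plane, $\omega=\partial_1u_2-\partial_2u_1$. Measures are the natural endpoint for our question: they include vortex sheets, and they are the setting of Delort's existence theorem for the Euler equations \cite{Del}.

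Much is known when $\omega$ is a function. If it is bounded, as in Yudovich's theory \cite{Yud}, H\"older and Sobolev regularity deteriorate in time \cite{BaCh,BN1}. De Nitti, Meyer and Seis \cite{DMS} identified $\exp(s\log^{1/2}|\nabla|)$ as the order of the derivatives that are propagated without loss. If $\omega\in L^p$ with $1<p<\infty$, then \eqref{eq:T} is well posed \cite{DL} and a logarithm of a derivative survives \cite{CDL,BN2}. For $\omega\in L^1$, Bouchut and Crippa \cite{BC} constructed a unique and compact flow, and uniqueness for \eqref{eq:T} was proved in \cite{CNSS}.

For measures, the estimate of Bouchut and Crippa is exactly critical, and they raised this case as an open problem \cite[Section 1.4]{BC}. Positive results are available under structural assumptions: for $BV$ fields \cite{Amb}, for singular integrals of $BV$ functions \cite{Ng}, and for point vortices on regular paths \cite{CLMN}. In the opposite direction, the vorticity of Depauw's field \cite{Dep} has infinite mass in space-time, and the example in \cite{Ng} concerns general singular kernels rather than the Biot--Savart law.

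We show that the threshold is set by the dimension of the vorticity. Fix a smooth, radially nonincreasing probability density $\varrho$ supported in the unit ball, let $\varrho_r=r^{-d}\varrho(\cdot/r)$, and define the entropy at scale $r$ by
\[
\mathcal E(r):=\int_0^1\!\!\int_{\R^d}|\omega*\varrho_r|\log(2+|\omega*\varrho_r|)\dd x\dd t .
\]
Under \eqref{eq:A}, one always has $\mathcal E(r)\lesssim|\log r|$ as $r\to0$.

\begin{theorem}[Propagation of regularity]\label{th:pos}
Let $d\ge2$. Assume \eqref{eq:A} and
\begin{equation}\label{eq:ent}
\liminf_{r\to0}\frac{\mathcal E(r)}{|\log r|}=0 .
\end{equation}
Then, for every bounded $\theta_0$, problem \eqref{eq:T} has exactly one bounded weak solution. It is transported by a measure-preserving flow, and for $0<|h|\le1/2$ it satisfies
\begin{equation}\label{eq:reg}
\|\theta(t,\cdot+h)-\theta(t,\cdot)\|_{L^1(B)}\le C\|\theta_0\|_{W^{1,\infty}}\frac{1+\mathcal E(|h|)}{|\log|h||},
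\end{equation}
where $C$ depends on $d$, $\varrho$, $B$ and $\|\omega\|_{L^\infty\mathcal M}$. Condition \eqref{eq:ent} holds in each of the following cases:
\begin{enumerate}
\item[(a)] for a.e.\ $t$, the measure $|\omega(t)|$ vanishes on all sets of Hausdorff dimension less than $d$;
\item[(b)] $u\in L^\infty((0,1);C^\alpha)$ for every $\alpha<1$.
\end{enumerate}
\end{theorem}

The proof is a short refinement of the arguments of \cite{CDL,BC}. Most of the paper is devoted to showing that the result cannot be improved, even if the singular part of the vorticity has a sign.

\begin{theorem}[Sharpness]\label{th:neg}
Let $d=2$ and $\alpha\in(0,1)$. There are a ball $B$ and a constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] There is a field $u$ satisfying \eqref{eq:A} and
\begin{equation}\label{eq:class}
\|u\|_{L^\infty((0,1);C^\alpha)}\le C,\qquad \curl u\ge-C,
\end{equation}
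for which \eqref{eq:T} has a nonzero bounded weak solution with $\theta_0=0$.
\item[(ii)] There are $\theta_0\in C_c^\infty$ and spatially Lipschitz fields $u_k$ satisfying \eqref{eq:A} and \eqref{eq:class} such that the corresponding solutions $\theta_k(1,\cdot)$ have no subsequence converging in $L^1$.
\end{enumerate}
\end{theorem}

By (ii), no modulus of continuity in $L^1$, however weak, is propagated in the class \eqref{eq:class}. Moreover, \eqref{eq:class} implies $|\omega(t)|(B_r(x))\lesssim r^{1+\alpha}$. Thus both (a) and (b) are sharp in the plane.

\begin{corollary}[Uniqueness criterion]\label{co}
Let $\varpi\not\equiv0$ be a concave modulus of continuity. Bounded solutions of \eqref{eq:T} are unique for all planar fields that satisfy \eqref{eq:A} and $|u(t,x)-u(t,y)|\lesssim\varpi(|x-y|)$ if and only if
\[
\limsup_{r\to0}\frac{\log\varpi(r)}{\log r}=1 .
\]
\end{corollary}

\begin{remark}[Comparison with Osgood's condition]
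Without a bound on the vorticity, the threshold is Osgood's condition \cite{CK}. Corollary \ref{co} admits much worse moduli, such as $r\exp(|\log r|^\beta)$ with $\beta<1$. Another combination of moduli of continuity with weak differentiability is studied in \cite{DPF}.
\end{remark}

\begin{remark}[Euler equations]
Theorem \ref{th:pos} applies to any Euler flow satisfying its hypotheses. The fields in Theorem \ref{th:neg} are not Euler flows, and we make no claim about uniqueness for the nonlinear problem.
\end{remark}

The counterexample uses the same vorticity to stir at many scales at once. Its building block is a vortex sheet that the fluid crosses at a rate exactly proportional to the sheet strength. Small oscillations of the sheet at a sequence of scales drive nearby particles apart as they leave it. One moving sheet also serves many scales in the recent disproof of Bressan's mixing conjecture by Bou-Rabee and Cooperman \cite{BRC}, where the fields are $BV$ and uniqueness therefore holds. We stretch by means of the classical Stokes drift. The use of random phases goes back to Pierrehumbert's model \cite{Pie,BCG}, and the drift argument in Lemma \ref{lm:pair} to Hajek \cite{Haj}.

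\subsection{Outline}
Section \ref{s:pre} collects the tools. Theorem \ref{th:pos} and Corollary \ref{co} are proved in Section \ref{s:pos}, and Theorem \ref{th:neg} in Section \ref{s:neg}.

\medskip
\emph{Notation.} We write $\jp z=1+|z|$ and $\nabla^\perp=(-\partial_y,\partial_x)$, and we identify $(x,y)\in\R^2$ with $z=x+iy$. Constants $C,c>0$ may change from line to line.

\section{Preliminaries}\label{s:pre}

\subsection{Difference quotients and superposition}
By \cite[Theorem 3.3 and Section 4]{BC}, there is a sublinear operator $\mathcal U$, of weak type $(1,1)$ and bounded on $L^2$, such that every divergence-free $v\in C_c^\infty$ satisfies
\begin{equation}\label{eq:dq}
|v(x)-v(y)|\le|x-y|\big(\mathcal U(\curl v)(x)+\mathcal U(\curl v)(y)\big)\quad\text{for a.e. }x,y.
\end{equation}
Splitting $f$ at height $\lambda$ gives
$|\{\mathcal Uf>\lambda\}|\lesssim\lambda^{-1}\int_{|f|>\lambda}|f|+\lambda^{-2}\int_{|f|\le\lambda}|f|^2$.
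Integrating over $\lambda\ge1$, we find for every ball $B'$ that
\begin{equation}\label{eq:llogl}
\int_{B'}\mathcal Uf\lesssim|B'|+\int|f|\log(2+|f|).
\end{equation}

We also use the superposition principle \cite[Section 3]{AC}: a nonnegative, bounded, compactly supported solution of \eqref{eq:T} is the family of time marginals of a measure on integral curves of $u$.

\subsection{Conjugate functions on quasicircles}
Let $\Gamma\ni0$ be a simple curve that is invariant under a horizontal translation. Assume that its curvature and the first two arclength derivatives of the curvature are bounded by $1$. Assume also the \emph{three-point condition}: each subarc has diameter at most $C_0$ times the distance between its endpoints. For periodic $f$ on $\Gamma$, set
\[
\|f\|:=\sup_{z,z'\in\Gamma}\frac{|f(z)-f(z')|}{\jp{z-z'}^{1/8}\jp{|z|+|z'|}^{1/8}}
+\sup_{z\in\Gamma}\jp z^{-1/8}\|\partial_\tau f\|_{C^{2,1/2}(\Gamma\cap B_1(z))},
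\]
where $\partial_\tau$ is the arclength derivative.

\begin{lemma}[Conjugation]\label{lm:conj}
Let $G$ be bounded, periodic and holomorphic on one side of $\Gamma$, with $\Re G=f$ on $\Gamma$. With $D=\dist(z,\Gamma)$ and $C=C(C_0)$, we have
\begin{equation}\label{eq:conj}
\|\Im G\|\le C\|f\|,\qquad|G^{(l)}(z)|\le C\|f\|\jp z^{1/8}\jp D^{1/8-l},\quad l=1,2,3.
\end{equation}
The local $C^{1/2}$ norm of $G'''$ obeys the same bound up to the boundary.
\end{lemma}

\begin{proof}
Let $z_0\in\Gamma$ be nearest to $z$. By Beurling's estimate \cite[Chapter III]{GM}, the harmonic measure of $\Gamma\setminus B_\rho(z_0)$ seen from $z'$ is at most $C(|z'-z_0|/\rho)^{1/2}$. Since $\frac18+\frac18<\frac12$, dyadic summation gives
\[
|\Re G(z')-f(z_0)|\le C\|f\|\jp z^{1/8}\jp D^{1/8}\quad\text{for }|z'-z_0|\le2\jp D .
\]
Interior and boundary Schauder estimates yield the bounds on the derivatives. By the three-point condition, both sides of $\Gamma$ are uniform domains \cite{GH}. That is, any $z,z'\in\Gamma$ are joined by an arc of length at most $C|z-z'|$ on which $D$ is at least $c$ times the arclength to the nearer endpoint. Integrating the bound on $G'$ along this arc controls the increments of $\Im G$.
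\end{proof}

\section{Propagation of regularity for the transport equation}\label{s:pos}

\begin{proof}[Proof of Theorem \ref{th:pos}]
\step1{The main estimate.}
The Biot--Savart kernel is harmonic away from the origin. It therefore differs from its mollification only in $B_r(0)$, and $\|u-u*\varrho_r\|_{L^1}\le Cr\|\omega\|_{\mathcal M}$. Put
\[
g=\mathcal U(\omega*\varrho_r)+r^{-1}|u-u*\varrho_r|.
\]
By \eqref{eq:dq}, $|u(x)-u(y)|\le(r+|x-y|)(g(x)+g(y))$. Let $\pi$ be a measure on pairs $(X,X')$ of integral curves in a fixed ball, with the time marginals of $X$ and $X'$ bounded by twice the Lebesgue measure. Differentiating in time and using \eqref{eq:llogl}, we get for all $s,t$
\begin{equation}\label{eq:key}
\int\log\Big(1+\frac{|X_t-X'_t|}r\Big)\dd\pi\le\int\log\Big(1+\frac{|X_s-X'_s|}r\Big)\dd\pi+C(1+\mathcal E(r)).
\end{equation}

\step2{Uniqueness and regularity.}
We may assume that $u$ vanishes near $\partial B$. Let $\theta$ be a solution with $\theta_0=0$ and $|\theta|\le1$. It vanishes outside $B$. Represent the solutions $(1\pm\theta)\mathbf 1_B$ by measures on curves, and couple these independently given the starting point. Divide \eqref{eq:key}, with $s=0$, by $|\log r|$. By \eqref{eq:ent}, $X=X'$ holds $\pi$-a.e., so $\theta=0$.

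Now apply the same argument to two copies of a representation of $\mathbf 1_B$, forward and backward in time. It shows that this representation is given by an a.e.\ invertible, measure-preserving flow $X_t$. Hence the solution is $\theta_0\circ X_t^{-1}$. Applying \eqref{eq:key} with $r=|h|$ to the curves passing through $x$ and $x+h$ at time $t$ gives
\[
\big|\{x\in B:\ |X_t^{-1}(x+h)-X_t^{-1}(x)|>|h|^{1/2}\}\big|\le C\frac{1+\mathcal E(|h|)}{|\log|h||},
\]
and \eqref{eq:reg} follows.

\step3{The sufficient conditions.}
We have
\[
\mathcal E(r)\le\int_0^1\!\!\int\log\big(2+Cr^{-d}|\omega(t)|(B_{2r}(x))\big)\dd|\omega(t)|(x)\dd t .
\]
In case (a), the lower local dimension of $|\omega(t)|$ equals $d$ at $|\omega(t)|$-a.e.\ point. Dominated convergence then gives \eqref{eq:ent}. If $u$ has modulus of continuity $\varpi$, then $|\omega*\varrho_r|\lesssim\varpi(r)/r$, and so
\begin{equation}\label{eq:mod}
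\mathcal E(r)\lesssim\log(2+\varpi(r)/r).
\end{equation}
This covers case (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co}]
By concavity, the upper limit is at most $1$. If it equals $1$, then \eqref{eq:mod} implies \eqref{eq:ent}. Otherwise $\varpi(r)\ge r^\alpha$ for some $\alpha<1$ and all small $r$, and Theorem \ref{th:neg} applies.
\end{proof}

\section{Construction of the counterexample}\label{s:neg}

We first build a vortex sheet that oscillates at about $n$ scales and separates particles by a factor $e^{\lambda n}$, with $\lambda$ as large as we wish. After mollification, the sheet is a thin shear layer. We fill this layer with much smaller copies of the construction, and iterate. The large value of $\lambda$ allows for wide gaps between successive generations, and these gaps make the velocity H\"older continuous.

Fix $M\ge40/(1-\alpha)$ and then a large integer $K$. Set
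\[
\sigma=K^{-10},\quad N=K^{21},\quad Y=\sigma^{-8},\quad L=\sigma^{-20},\quad R=\sigma^{-100},\quad r_j=R^{-j}.
\]
We let $T\in[2\pi N,4\pi N]$, and we let $n$ be an integer that is large depending on $K$. Unless stated otherwise, constants in this section are absolute.

\subsection{Permeable vortex sheets}
Let $\Gamma(t)$ be a smooth simple curve that is invariant under $z\mapsto z+1$. Denote its upper and lower sides by $\Omega^\pm$, the unit normal into $\Omega^+$ by $\nu$, the normal velocity by $V$, and put $\tau=i\nu$. For a pair $F=(F^+,F^-)$, define
\[
P^\pm F:=\Re F^\pm+T^{-1}\Im(F^+-F^-).
\]
We call $(\Gamma,F)$ a \emph{permeable sheet} if $F^\pm$ is holomorphic in $\Omega^\pm$, the functions $F^++iz$ and $F^-$ are periodic and bounded, and
\begin{equation}\label{eq:sheet}
\partial_\tau P^\pm F=-V\quad\text{on }\Gamma .
\end{equation}
Set $u=\nabla^\perp\Re F^\pm$ in $\Omega^\pm$ and $\gamma=\partial_\tau\Im(F^+-F^-)$. The Cauchy--Riemann equations give
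\begin{equation}\label{eq:flux}
u^+-u^-=\gamma\tau,\qquad u^\pm\cdot\nu-V=\gamma/T .
\end{equation}
Thus $u$ is divergence free, and its vorticity is $\gamma\,\mathcal H^1|_\Gamma$, with mass $1$ per period. The flat sheet
\[
\Gamma_{n-1}(t)=\{y=1-t/T\},\qquad F_{n-1}=(-iz,0),\qquad\gamma_{n-1}=1
\]
is an example.

For $j=n,\dots,2n$, we obtain $\Gamma_j$ from $\Gamma_{j-1}$ by adding random wave \emph{packets}, repeated periodically. Candidates appear at the times of a Poisson process of rate $(LTr_j^2)^{-1}$. Each has a position sampled from the current measure $\gamma_{j-1}\mathcal H^1|_{\Gamma_{j-1}}$ on one period, and independent uniform marks $\varphi\in[0,2\pi]$ and $\xi\in[0,1]$. A candidate becomes a packet if no living packet of level $j$ has its center within distance $3Lr_j$. The center $p\in\Gamma_{j-1}$ and the clock $s$ of a packet evolve by
\begin{equation}\label{eq:center}
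\dot p=u_{j-1}^+(p)-T^{-1}\gamma_{j-1}(p)\nu,\qquad\dot s=\gamma_{j-1}(p)/r_j ,
\end{equation}
and the packet lives while $0\le s\le4\pi N$.

The \emph{coordinates of the packet} have origin $p$, unit length $r_j$, time $s$, and axes $-\tau,\nu$ frozen at birth. In these coordinates, $\Gamma_{j-1}$ is locally a graph $y=g(x,s)$. We replace it by
\begin{gather*}
y=g+w,\qquad w=\partial_x\big(\chi(x/L)\zeta\big),\\
\zeta=\lambda\big[(1-\cos s)\cos(x-\varphi)+\sin s\,\sin m(x-\varphi)\big].
\end{gather*}
Here $\chi\in C_c^\infty((-1,1);[0,1])$ equals $1$ on $[-\frac12,\frac12]$, and
\[
(m,\lambda^2)=(2,a/N)\ \text{ for }s\le2\pi N,\qquad(m,\lambda^2)=(1,\xi K/N)\ \text{ for }s>2\pi N ,
\]
with a small absolute constant $a>0$. Note that $\lambda\le\sigma$, and that $w=0$ whenever $s\in2\pi\mathbb Z$. The construction is adapted: the sheets at time $t$ depend only on the random choices made up to time $t$.

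\subsection{A priori estimates}

\begin{lemma}[Existence and bounds]\label{lm:apr}
For each $j$, there is $F_j$, unique up to constants, such that $(\Gamma_j,F_j)$ is a permeable sheet. Let $z_0\in\Gamma_j$, and let $z_0'\in\Gamma_{j-1}$ be the corresponding point. With $r_j$ as unit of length and $\gamma_{j-1}(z_0')$ as unit of velocity, the following hold.
\begin{enumerate}
\item[(a)] The curvature of $\Gamma_j$ and its first two derivatives are at most $1$, and $\Gamma_j\cap B_{R/4}(z_0)$ is a graph of slope at most $1$.
\item[(b)] We have $u_j^\pm(z_0)=u^\pm_{j-1}(z_0')+O(\sigma)$, $\gamma_j(z_0)=1+O(\sigma)$, and
\[
\|(F_j^\pm)''\|_{C^{1,1/2}(\Omega^\pm_j\cap B_1(z_0))}\le C\sigma .
\]
\item[(c)] If $z_0$ is nearest to $z$ and $D=|z-z_0|\ge1$, then $|\nabla^l(u_j-u_{j-1})(z)|\le C\sigma D^{-3/4-l}$ for $l\le2$.
\end{enumerate}
In particular, in the original units, $2^{-n}\le\gamma_j\le2^n$ and $|u_j|\le4^n$.
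\end{lemma}

\begin{proof}
We argue by induction and put $z_0=0$. From (a) and (b) at the previous level we only use the bounds with $C\sigma$ replaced by $1$, so constants do not accumulate.

\step1{Geometry.}
Within distance $R$ of $z_0$, the derivatives of $u_{j-1}^\pm$ and $\gamma_{j-1}$ and the curvature of $\Gamma_{j-1}$ are $O(1/R)$. By \eqref{eq:flux}, the field in \eqref{eq:center} transports $\Gamma_{j-1}$. During the life of a packet, the tangent at its center therefore turns by $O(T/R)$, and the distances to nearby centers change by a factor $1+O(T/R)$. Hence living centers stay $2.9L$ apart, and $\|g\|_{C^4}=O(L^2/R)$ on each packet. So $\Gamma_j$ is well defined and (a) holds.

The natural map $\Gamma_{i-1}\to\Gamma_i$ moves points by $O(\sigma r_i)$ and is bi-Lipschitz with constant $1+O(\sigma)$. Given two points whose original distance lies between $r_i/8$ and $r_{i-1}/8$, compare them with the corresponding points on $\Gamma_i$ and use (a). For larger distances, compare with the flat sheet. This proves the three-point condition with an absolute constant. Lengths and strengths change by a factor $1+O(\sigma)$ per level, while scales change by the factor $R$. The same comparison therefore gives
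\begin{equation}\label{eq:wt}
\gamma_{j-1}(z)\le C\jp z^{1/100},\qquad\mathcal H^1(\Gamma_{j-1}\cap B_\rho(z))\le C\rho^{1+1/100}\quad(\rho\ge1).
\end{equation}

\step2{Extension across the old sheet.}
Extend $F_{j-1}^\pm$ across $\Gamma_{j-1}$ by Whitney's theorem, keeping the periodicity and, up to a constant, the bound in (b). Within distance $2$ of $\Gamma_{j-1}$, the local $C^{2,1/2}$ norm of $\bar\partial F^\pm_{j-1}$ is $O(\gamma_{j-1}/R)$. Multiply $\bar\partial F^\pm_{j-1}$ by a cut-off that is supported in this neighborhood and equals $1$ within distance $1$. Let $\mathcal C^\pm$ be the periodic Cauchy transform of the product. Then $F^\pm_{j-1}-\mathcal C^\pm$ is holomorphic in $\Omega_j^\pm$. By \eqref{eq:wt}, dyadic summation and Schauder estimates, $\|\mathcal C^\pm\|\le C/R$ on $\Gamma_j$. Likewise, the derivatives of $\mathcal C^\pm$ obey \eqref{eq:conj} with $\|f\|$ replaced by $1/R$.

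\step3{The boundary problem.}
We seek $F_j=F_{j-1}-\mathcal C+G$, with $G^\pm$ bounded, periodic and holomorphic. Along a graph $y=f(x,s)$ in the coordinates of a packet, \eqref{eq:sheet} reads
\[
\frac{\mathrm d}{\mathrm dx}P^\pm F=\partial_sf+\dot p_2-\dot p_1\partial_xf .
\]
Subtracting the equations for $f=g+w$ and $f=g$, we see that \eqref{eq:sheet} becomes
\begin{equation}\label{eq:G}
P^\pm G=P^\pm\mathcal C+E^\pm\quad\text{on }\Gamma_j,\text{ modulo constants}.
\end{equation}
Here $E^\pm=0$ outside the packets, and in a packet
\[
E^\pm=\partial_s(\chi\zeta)-\dot p_1w-\big[P^\pm F_{j-1}(x,g+w)-P^\pm F_{j-1}(x,g)\big].
\]
We have $\partial_yP^\pm F=-u_1^\pm+(u_2^+-u_2^-)/T$. By \eqref{eq:center} and \eqref{eq:flux}, the velocity of the center cancels, and
\begin{equation}\label{eq:E}
E^+=\partial_s(\chi\zeta)+O(L/R),\qquad E^-=\partial_s(\chi\zeta)+w+O(L/R)
\end{equation}
in local $C^{3,1/2}$ norms, in the units of the packet. With \eqref{eq:wt}, this gives $\|E^\pm\|\le C\sigma$.

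Given a function $\mu$ on $\Gamma_j$, solve the Dirichlet problems $\Re G^\pm=P^\pm\mathcal C+E^\pm-\mu/T$. By Lemma \ref{lm:conj}, the map $\mu\mapsto\Im(G^+-G^-)$ is a contraction, with constant $C/T$. Hence \eqref{eq:G} has a unique solution, and $\|G^\pm\|\le C\sigma$. The seminorms for different base points are equivalent, so $F_j$ does not depend on $z_0$. Now (b) and (c) follow from \eqref{eq:conj}.
\end{proof}

We next describe the flow above a packet. For $A\in[0,1]$, let $\Psi^1$ be the bounded harmonic function in $\{y>0\}$ with boundary values $A\partial_s\zeta$. Let $\Psi^2$ be the one with boundary values $-A\partial_x\zeta\,\partial_y\Psi^1$. Both are finite sums of exponentials, hence defined in the whole plane. Put $\Psi=\Psi^1+\Psi^2$.

\begin{lemma}[Local model]\label{lm:model}
In the coordinates of a packet of level $j$, let $(x,y)\in\Omega_j^+$ satisfy $|x|\le1.3L$ and $|y|\le2Y$. If $|A-\chi(x/L)|\le\sigma^4$, then at this point the velocity relative to the center is
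\[
u_j=T^{-1}e_2+\nabla^\perp\Psi+\mathcal R,\qquad|\mathcal R|\le C\sigma^3,\quad|\nabla\mathcal R|\le C\sigma^3\jp y^{-7/4}.
\]
Above a point of $\Gamma_{j-1}$ that is not within $1.1L$ of any center, the same holds with $\Psi=0$, in coordinates attached to that point by \eqref{eq:center}.
\end{lemma}

\begin{proof}
Take the point of $\Gamma_j$ below $(x,y)$ as base point and origin, and let $L'=\sigma^{-16}$. In $B_{L'}$, the sheet is the graph of $A\partial_x\zeta+O(\sigma^5)$. By Taylor's formula, $\Psi=A\partial_s\zeta+O(\sigma^3)$ on it. By \eqref{eq:G}, \eqref{eq:E} and $\sigma/T\le\sigma^3$, the harmonic function $W=\Re G^+-\Psi$ is, up to a constant, $O(\sigma^3\jp z^{1/4})$ on $\Gamma_j\cap B_{L'}$, with the same bound in local $C^{3,1/2}$ norms. On $\Omega_j^+\cap\partial B_{L'}$, it is $O(\sigma L'^{1/4})$. Beurling's estimate gives
\[
|W(z)|\le C\sigma^3\jp z^{1/4}+C\sigma L'^{1/4}(|z|/L')^{1/2}\le C\sigma^3\jp z^{1/4}\quad\text{for }|z|\le5Y.
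\]
Hence $|\nabla^lW|\le C\sigma^3\jp y^{1/4-l}$ at our point, for $l=1,2$. The remaining part $F_{j-1}^+-\mathcal C^+$ contributes the relative velocity $e_2/T+O(L/R)$, with gradient $O(1/R)$. The proof in the absence of a packet is the same.
\end{proof}

\subsection{Stretching near the sheet}
Let $v=u_{2n}+e$, where $e$ is any adapted divergence-free field with $\|e\|_{C^2}\le4^{-n}$. Denote the filtration by $\mathcal F_t$; it may also contain randomness that is independent of the future candidates and marks. Let $Z_j(t)$ be the set of points above $\Gamma_j(t)$ at distance $R^{-1/2}r_j$.

\begin{lemma}[Passage through one level]\label{lm:pass}
Let $n\le j\le2n$, and let a trajectory $X$ of $v$ lie on $Z_j$ at a stopping time $t_j$. Then it stays above $Z_j$ until it reaches $Z_{j-1}$, at a time $t_{j-1}\le t_j+2^nr_{j-1}$. Moreover,
\begin{equation}\label{eq:crude}
\int_{t_j}^{t_{j-1}}\sup_{|z-X|\le R^{-1/2}r_j/2}\big(|\nabla v|+r_j|\nabla^2v|\big)\dd t\le R^2 .
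\end{equation}
If $\mathcal D$ is the derivative of the flow from $t_j$ to $t_{j-1}$ along $X$, and $b$ is an $\mathcal F_{t_j}$-measurable unit vector, then
\begin{equation}\label{eq:gain}
\E\big[\log|\mathcal Db|\ \big|\ \mathcal F_{t_j}\big]\ge c\log^2K .
\end{equation}
\end{lemma}

\begin{proof}
We use $r_j$ as unit of length, and the value of $\gamma_{j-1}$ at the foot point of $X$ on $\Gamma_{j-1}$ as unit of velocity. A prime denotes the derivative in the corresponding time. Let $D$ be the distance to $\Gamma_j$, and $y$ the signed distance to $\Gamma_{j-1}$. Summing Lemma \ref{lm:apr}(c) over the finer levels, we get for large $n$
\begin{equation}\label{eq:fine}
|\nabla^l(v-u_j)|\le C(RD)^{-3/4}D^{-l}\qquad\text{for }l\le2,\quad\tfrac12R^{-1/2}\le D\le2R^{1/2}.
\end{equation}

\step1{Small and large heights.}
If $R^{-1/2}\le D\le1/T$, then \eqref{eq:flux}, Lemma \ref{lm:apr}(b) and \eqref{eq:fine} give
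\[
D'=T^{-1}(1+O(\sigma))+O(R^{-3/8}).
\]
So $D$ increases to $1/T$ and never falls below this value again. If $Y\le y\le R^{1/2}$, then Lemma \ref{lm:apr}(c) gives
\[
y'=T^{-1}+O(\sigma y^{-3/4}+R^{-3/8})\ge(2T)^{-1},\qquad|\nabla v|\le C(\sigma y^{-7/4}+R^{-1}).
\]
In both ranges, the time integral of $|\nabla v|$ is bounded. It remains to treat the phase in between, where the error \eqref{eq:fine} can be absorbed in $\mathcal R$.

\step2{Averaging.}
Call a packet \emph{relevant} if its center is within $1.2L$ of the foot point of $X$ at its birth, or at the start of this phase if it is already alive. Packets live for a time at most $3T\ll L$, and $X$ moves with speed $O(\sigma)$ relative to nearby centers. Hence at most one relevant packet is alive at any time. Lemma \ref{lm:model} applies throughout its life, with $A=\chi(x_0/L)$, where $(x_0,y_0)$ is the initial position of $X$ in its coordinates. When no relevant packet is alive, the lemma applies with $\Psi=0$.

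We compute the effect of one period in $s$, taking $\varphi=0$ to simplify the formulas. Let $\phi_1=e^{-y}\cos x$, $\phi_2=e^{-my}\sin mx$ and $b_i=\nabla^\perp\phi_i$. Then $\Psi^1=A\lambda(\phi_1\sin s+\phi_2\cos s)$. The first-order displacement $A\lambda((1-\cos s)b_1+\sin s\,b_2)$ vanishes after one period. At second order, $\Psi^1$ contributes $A^2\lambda^2$ times
\[
\pi(b_2\cdot\nabla b_1-b_1\cdot\nabla b_2)=\pi\nabla^\perp(b_2\cdot\nabla\phi_1)=-\pi m\nabla^\perp\big(e^{-(m+1)y}\cos(m-1)x\big).
\]
A direct computation gives $\int_0^{2\pi}\Psi^2\dd s=A^2\lambda^2\pi m\,e^{-(m-1)y}\cos(m-1)x$. Therefore one period moves $X$ by
\begin{equation}\label{eq:period}
\frac{2\pi}Te_2+A^2\lambda^2\nabla^\perp H_m(x-\varphi,y)+O(\sigma^3),
\end{equation}
where
\[
H_1=\pi(1-e^{-2y}),\qquad H_2=2\pi(e^{-y}-e^{-3y})\cos x .
\]
The derivative of the flow over that period is
\begin{equation}\label{eq:dperiod}
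I+A^2\lambda^2\nabla\nabla^\perp H_m(x-\varphi,y)+O(\sigma^3\jp y^{-7/4}).
\end{equation}
Since $a$ is small, $y$ increases at a rate between $1/(2T)$ and $2/T$, up to oscillations of size $O(\sigma)$. With Step 1, the whole passage lasts at most $CTR^{1/2}$. This proves all claims except \eqref{eq:gain}.

\step3{The effect of one packet.}
Consider a relevant packet whose life lies within this phase. Let $\beta=2\pi N/T\in[\frac12,1]$, and note that $N\sigma^3=K^{-9}$. By \eqref{eq:period} and \eqref{eq:dperiod}, its first $N$ periods agree, up to $O(K^{-9})$, with the time-one flow of $\beta e_2+aA^2\nabla^\perp H_2(x-\varphi,y)$. The derivative $\mathcal B$ of the latter flow satisfies
\[
\mathcal B=I+O(ae^{-y_0}),\qquad\mathcal B_{21}=-2\pi aA^2\kappa\cos(x_0-\varphi)+O(a^2e^{-y_0}),
\]
where $\kappa=\int_0^1(e^{-(y_0+\beta t)}-e^{-3(y_0+\beta t)})\dd t$ is comparable to $e^{-y_0}$.

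In the last $N$ periods, the leading terms in \eqref{eq:dperiod} are horizontal shears, whose partial products have norm $O(K)$. The derivative over the whole life is thus
\[
\mathcal S\mathcal B+O(K^{-7}),\qquad\mathcal S=I+\xi\Lambda\,e_1\otimes e_2 ,
\]
where $\Lambda$ is comparable to $KA^2e^{-2y_0}$ and does not depend on $\xi$. As $\|(\mathcal S\mathcal B)^{-1}\|\le CK$, the error changes logarithms of lengths by $O(K^{-6})$.

Let $b$ be a unit vector determined by the past, and $b'=\mathcal Bb$. The elementary bound $\int_0^1\log|p+\xi q|\dd\xi\ge\log\max(|p|,|q|)-C$ gives
\begin{equation}\label{eq:xi}
\E_\xi\log|\mathcal Sb'|\ge\log\max(1,\Lambda|b'_2|)-C .
\end{equation}
So the expected gain in logarithmic length is at least $-C$.

Call the packet \emph{good} if $A=1$ and $y_0\le\frac18\log K$. We claim that then $|b_2'|\ge cae^{-y_0}$ with probability at least $1/3$. This is clear if $|b_2|\ge Cae^{-y_0}$. Otherwise $|b_1|\ge\frac12$ and
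\[
b_2'=b_2-2\pi a\kappa\cos(x_0-\varphi)b_1+O(a^2e^{-y_0}).
\]
Whenever $|\cos(x_0-\varphi)|\ge\frac12$, one of the marks $\varphi$ and $\varphi+\pi$ then satisfies the claim, because $a$ is small. By \eqref{eq:xi}, the expected gain of a good packet is at least $\frac13\cdot\frac58\log K-C$.

\step4{Summation over the packets.}
Each complete relevant packet raises $X$ by at least $1/2$. So at most $C\log K$ of them start below height $\log K$. By \eqref{eq:dperiod}, one that starts at height $y_0\ge\log K$ changes the logarithmic length by at most
\[
C(Ke^{-2y_0}+e^{-y_0}+K^{-9}\jp{y_0}^{-7/4}),
\]
and the sum of these terms is bounded. A packet already alive at the start of the phase costs at most $\log(CK)$. The intervals without a relevant packet cost at most $CT\sigma^3$.

Finally, the time spent below height $\frac18\log K$ contains $c\log K$ consecutive windows of length $4T$. For $0<\rho\le4$, candidates within distance $\rho L$ of the foot point arrive at a rate comparable to $\rho/T$. Hence, given the past, the following has probability at least $c$ in each window. No candidate appears within $4L$ during the first three quarters, and the first one to do so in the last quarter lies within $L/4$. That candidate is accepted and is good. The expected number of good packets is therefore at least $c\log K$. Altogether, the expected gain is at least $c\log^2K-C\log K$.
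\end{proof}

\begin{lemma}[Separation of pairs]\label{lm:pair}
There is $q=q(K)>0$ with the following property. Let $X$ lie on $Z_{2n}$ at a stopping time $t_{2n}$. Let $X'$ be an adapted continuous curve that is a trajectory of $v$ whenever it lies in the balls in \eqref{eq:crude}. If $|X-X'|\ge R^{-2Mn}$ at time $t_{2n}$, then $|X-X'|\ge e^{-n}r_{n-1}$ at time $t_{n-1}$, with conditional probability at least $1-e^{-qn}$.
\end{lemma}

\begin{proof}
Let $S_j=\log^+(r_j/|X-X'|)$, evaluated at $t_j$. By \eqref{eq:crude}, there are constants $B_1\le B_2$, depending on $K$, with two properties. First, $S_{j-1}\le S_j+B_1$ always. Second, if $S_j\ge B_2$, then $|S_{j-1}-S_j|\le B_1$, and $X'-X$ follows the linearized flow up to a relative error $1/2$. In the second case, \eqref{eq:gain} gives
\[
\E[S_{j-1}-S_j\mid\mathcal F_{t_j}]\le\log(2R)-c\log^2K\le-(2M+1)\log R .
\]
The last inequality holds for large $K$, because $\log R=1000\log K$. For small $q$, it follows that
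\[
\E[e^{2qS_{j-1}}\mid\mathcal F_{t_j}]\le R^{-4qM}e^{2qS_j}+e^{4qB_2}.
\]
Since $S_{2n}\le2Mn\log R$, iteration yields $\E[e^{2qS_{n-1}}\mid\mathcal F_{t_{2n}}]\le C(K)$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Construction of the perturbation}
We now localize the sheet. Put
\[
\delta=2^{-n},\qquad\eta=8^{-n},\qquad\ell=R^n,\qquad\eps=R^{-8n}.
\]
For $\delta T\le t\le(1-\delta)T$, let $\psi$ be the stream function of $u_{2n}*\varrho_\eps$. By harmonicity, this field equals $u_{2n}$ at distance more than $\eps$ from $\Gamma_{2n}$. By Lemma \ref{lm:apr}(c), it is $R^{-n/2}$-close in $C^2$ to $0$ for $y\le\delta/2$, and to $-e_1$ for $y\ge1-\delta/2$. After adding a constant, we can therefore modify $\psi$ in these two regions, by $O(R^{-n/3})$ in $C^3$, so that it is constant near $y=0$ and equals $y-\frac12$ near $y=1$. Define
\[
\phi=\psi-\tfrac12y^2\ \text{ for }0\le y\le1,\qquad\phi=0\ \text{ for }y\ge1,\qquad\phi(-z)=\phi(z).
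\]
Let $\Phi$ be the product of $\phi$ with a cut-off in $x$ that equals $1$ for $|x|\le(1-\delta)\ell$ and vanishes for $|x|\ge\ell$. At all other times, set $\Phi=0$. Then $\Phi$ is $C^{1,1}$ in space, it is supported in $\{|x|\le\ell,\ |y|\le1\}$, and
\begin{equation}\label{eq:Phi}
\Delta\Phi\ge-1-R^{-n/4},\qquad|\nabla\Phi|\le C4^n,\qquad|\nabla^2\Phi|\le\tfrac12R^{9n}.
\end{equation}

A \emph{cell} of order $n$, action $T$ and size $h$ for a field $U$ consists of a trajectory of $U$, a fixed rotation, and an increasing bi-Lipschitz clock that maps a time interval, the \emph{life} of the cell, onto $[0,T]$. We use rotated coordinates centered on the trajectory, with unit length $h$ and with the clock as time. In these coordinates, we require that $U$ has the form
\begin{equation}\label{eq:cell}
(1+\eta)(-y,0)+e_0,\qquad\|e_0\|_{C^2}\le R^{-n}\quad\text{on }\{|x|\le2\ell,\ |y|\le2\}.
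\end{equation}
The \emph{body} of the cell is the set, carried by the flow of $U$, that equals $\{|x|\le(1+\delta)\ell,\ |y|\le1+\delta\}$ at birth. During the life, it contains $\{|x|\le\ell+1,\ |y|\le1+\frac34\delta\}$.

To \emph{activate} the cell means to add $\nabla^\perp\Phi$ to $U$ in these coordinates, using an independent copy of the random sheet. Call the result $U'$. The perturbation is supported inside the body. Hence $U'$ carries the body as $U$ does, and the flow outside the body is unchanged. By \eqref{eq:Phi} and \eqref{eq:cell}, $\curl U'\ge0$ on the support of the perturbation.

By symmetry, we only discuss the half $y>0$. For $\delta T\le t\le(1-\delta)T$, $|x|\le(1-\delta)\ell$ and $\delta/2\le y\le1-\delta/2$, we have
\begin{equation}\label{eq:Uprime}
U'=u_{2n}*\varrho_\eps+e,\qquad\|e\|_{C^2}\le3\eta .
\end{equation}
Let $D$ be the signed distance to $\Gamma_{2n}$, let $r=r_{2n}$, and let $\gamma,\tau,\nu$ be evaluated at the nearest point. Let $\varrho_1$ be the one-dimensional marginal of $\varrho$. For $|D|\le R^{-1/2}r$, Lemma \ref{lm:apr} and \eqref{eq:flux} give
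\begin{equation}\label{eq:layer}
\nabla U'=\frac\gamma\eps\varrho_1\Big(\frac D\eps\Big)\tau\otimes\nu+O\Big(\frac\gamma r\Big),\qquad|\nabla^2U'|\le\frac{C\gamma}{\eps^2},
\end{equation}
and, along trajectories,
\begin{equation}\label{eq:cross}
\dot D=\frac\gamma T+O\Big(\gamma\frac{\eps+|D|}r+\eta\Big),\qquad|\dot\tau|\le\frac{C\gamma}r .
\end{equation}
In particular, a particle crosses this region monotonically, and the time integral of $|\nabla U'|$ during the crossing is at most $CT$.

\begin{lemma}[Cells within a cell]\label{lm:cells}
An activated cell of order $n$, action $T$ and size $h$ contains finitely many cells for $U'$, of order $2n$, action $(1-C\delta)T$ and size $hR^{-Mn}$, with the following properties.
\begin{enumerate}
\item[(a)] They are chosen in an adapted way, and their clocks are at most $R^{9n}$ times faster than that of the parent.
\item[(b)] Their bodies are disjoint and fill a fraction at least $1-C\delta$ of the parent's body.
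\item[(c)] In the parent's coordinates, they live during $[\delta T,(1-\frac32\delta)T]$, in the region $|D|\le2\eps$, $|x|\le(1-\frac32\delta)\ell$, or in its image under $z\mapsto-z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\{\varrho_1\ge\delta\}=[-b,b]$, so that $\int_{-b}^b\varrho_1\ge1-2\delta$. Divide $[\delta T,(1-2\delta)T]$ into slots of length about $R^{-9n}$. At the end of each slot, consider the \emph{band} of particles that crossed the curve $\{D=-b\eps,\ |x|\le(1-2\delta)\ell\}$ during that slot.

Since $T4^n\ll\delta\ell$, these particles never reach the region of the cut-off in $x$. By \eqref{eq:cross}, they cross only once. So the bands are disjoint material sets. As the sheet has mass $1$ per period, \eqref{eq:cross} also shows that their total area is $2\ell(1-O(\delta))$.

By \eqref{eq:Phi}, the flow has bounded distortion during a slot, so the boundary of a band has length at most $C2^n\ell$. Keep the squares of a grid of mesh $R^{-Mn/2}$ that lie in the band. Tile each square with rectangles of the shape of a body of order $2n$ and size $R^{-Mn}$, aligned with $-\tau$ and $\nu$ at its center. Since $M\ge40$, these two operations lose a fraction $O(\delta)$ of the total area.

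Let the center of each rectangle follow $U'$. Define the rate of its clock as $\curl U'$ at the center, divided by $1+8^{-2n}$. While $|D|\le b\eps$, \eqref{eq:layer} and \eqref{eq:cross} show that $\nabla U'$ agrees near the rectangle with a shear in the frozen frame, up to the relative error
\[
C\big(T\delta^{-1}\eps/r+R^{-Mn/2}/r+R^{2n-Mn}/(\delta\eps)\big)\le R^{-5n}.
\]
The rectangle has aspect ratio about $R^{2n}$, so \eqref{eq:cell} holds with $2n$ in place of $n$. The second derivatives are controlled by \eqref{eq:layer}. Before $D$ reaches $b\eps$, the clock advances by
\[
(1+O(\delta))\int\frac\gamma\eps\varrho_1\Big(\frac D\eps\Big)\dd t=(1+O(\delta))\,T .
\]
This takes a time at most $CT2^n\eps\ll\delta$. We stop the clock at $(1-C\delta)T$.
\end{proof}

\subsection{Proof of the loss of compactness}

\begin{proof}[Proof of Theorem \ref{th:neg}]
\step1{The velocity field.}
Let $n_k=2^{k-1}n_1$, with $n_1$ large. Let $U_0$ be a smooth, steady, compactly supported, divergence-free field that equals $(1+8^{-n_1})(-y,0)$ on a large ball. It has a cell of order $n_1$, action $T_1=4\pi N$ and size $h_1=1$, with life $[0,T_1]$. This is the first generation. Given $U_{k-1}$, activate all cells of generation $k$ to obtain $U_k$. Lemma \ref{lm:cells} then provides generation $k+1$.

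Since $\sum_k2^{-n_k}$ is small, all actions remain at least $2\pi N$. For the same reason, the bodies of each generation have total area at least $1$. The sizes satisfy $h_k\le R^{-Mn_k/2}$ for $k\ge2$, and the clocks of generation $k$ have rate at most $R^{9n_k}$. By \eqref{eq:Phi},
\[
\|\nabla(U_k-U_{k-1})\|_{L^\infty}\le R^{18n_k},\qquad\|U_k-U_{k-1}\|_{L^\infty}\le h_kR^{18n_k}.
\]
As $M(1-\alpha)\ge40$, interpolation gives $\|U_k-U_{k-1}\|_{L^\infty C^\alpha}\le CR^{-2n_k}$ for $k\ge2$. Hence $U_k\to U$ in $L^\infty C^\alpha$. All these fields have a common compact support, and their vorticity is at least $\min\curl U_0$. Since the vorticity has zero mean, its mass is uniformly bounded.

\step2{Separation passes from one generation to the previous one.}
Fix $k$. Let $X$ and $X'$ be trajectories of $U_k$, with $X$ in the body of a cell of generation $k+1$. Then $X$ lies in nested bodies of generations $1,\dots,k$. In the cell of generation $i$, it crosses the mollified sheet and then reaches $Z_{2n_i}$, at a stopping time $t_i^*$. These times increase as $i$ decreases. Let $\mathcal A_i$ be the event
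\[
|X-X'|(t_i^*)\ge h_iR^{-2Mn_i}.
\]
We claim that on $\mathcal A_i$, with conditional probability at least $1-e^{-qn_i}$, the event $\mathcal A_{i-1}$ occurs. For $i=1$, the conclusion is instead that $|X-X'|(T_1)\ge R^{-2n_1}$.

Work in the cell of generation $i$, and write $n=n_i$. Later generations act only within distance $2\eps$ of the sheet. By \eqref{eq:Uprime}, Lemma \ref{lm:pair} therefore applies; the passages take a total time much less than $\delta$. With the stated probability, the separation is at least $e^{-n}r_{n-1}$ when $X$ reaches $Z_{n-1}$.

After this time, Lemma \ref{lm:apr}(c) shows that the distance $D$ from $X$ to the flat line $\Gamma_{n-1}$ grows at a rate at least $1/(2T)$, until $\Phi$ is switched off. On the ball of radius $r_n$ around $X$, the velocity gradient is at most $C(1+r_n^{3/4}D^{-7/4})$. Its integral over the rest of the life is at most $CT$. So the separation at the end of the life is at least $R^{-2n}$. This settles the case $i=1$.

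At that moment, $X$ is at distance at least $\delta/2$ from the boundary of the body. Indeed, $|x|\le\ell$, and the vertical velocity is at most $R^{-n}$ where $|y|\ge1$. Now pass to the units of the parent cell, whose order is $n'=n/2$. The separation and the distance to the boundary are both at least $R^{-(M+4)n'}$. From now on, $U_k=U_{i-1}$ in the body. By \eqref{eq:layer} and \eqref{eq:cross}, the flow of $U_{i-1}$ distorts distances near $X$ by at most $e^{CT}$ up to time $t^*_{i-1}$. The separation at that time is thus at least $e^{-CT}R^{-(M+4)n'}\ge R^{-2Mn'}$. This proves the claim.

Consequently, for large $n_1$, the final separation is at least $R^{-2n_1}$ with conditional probability at least $1/2$ on $\mathcal A_k$.

\step3{The flows are not precompact.}
Let $X^k_t$ be the flow of $U_k$, and let $B$ be a ball containing all the supports. Put $\rho=h_kR^{-2Mn_k}$. The field $U_k$ has Lipschitz constant at most $R^{19n_k}$. If two trajectories come within distance $\rho$, they are therefore within $C\rho$ at one of $O(T_1R^{19n_k})$ fixed times. By incompressibility, the set of such pairs $(z,z')\in B\times\R^2$ has measure at most
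\[
C|B|T_1R^{19n_k}\rho^2=o(h_k^2).
\]
The initial points that lie in a body of generation $k+1$ form a set of area at least $1$. Membership in this set is decided before the time $t_k^*$. Hence Step 2 shows that
\[
m_k:=\fint_{|h|<h_k}\big|\{z\in B:\ |X^k_{T_1}(z+h)-X^k_{T_1}(z)|\ge R^{-2n_1}\}\big|\dd h
\]
satisfies $\E\,m_k\ge\frac12-o(1)$. Since $m_k\le|B|$, Fatou's lemma provides a realization with $\limsup_km_k>0$. Fix it. As $h_k\to0$, the maps $X^k_{T_1}$ are not equicontinuous under translations in $L^1(B)$, and so they are not precompact.

\step4{Conclusion.}
Rescale time so that $T_1=1$. Let $f\in C_c^\infty$ agree on $B$ with a suitable coordinate function. By Step 3, along a subsequence, $g_k:=f\circ X_1^k$ converges weakly in $L^2$ to some $g$ with $\|g\|_{L^2}<\|f\|_{L^2}$.

Let $\theta_k$ solve \eqref{eq:T} with velocity $U_k$ and datum $g_k-g$. These solutions are uniformly bounded, and they are equicontinuous in time for the weak topology. A subsequence thus converges weakly, at each time, to a bounded solution $\theta$ with velocity $U$ and datum $0$. Moreover,
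\[
\int\theta(1)f=\lim_k\int(g_k-g)g_k=\|f\|_{L^2}^2-\|g\|_{L^2}^2>0 .
\]
This proves (i). For (ii), set $u_k(t,z)=-\overline{U_k(1-t,\bar z)}$. Time reversal and reflection each change the sign of the vorticity, so the lower bound is preserved. The solution with datum $f(\bar z)$ equals $g_k(\bar z)$ at time $1$. These functions are uniformly bounded and have no strongly convergent subsequence.
\end{proof}

\end{document}
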